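\documentclass[11pt]{amsart}
\usepackage[headings]{fullpage}
\usepackage{amssymb,amsmath,mathrsfs}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]

\def\BR{\mathbb R}
\def\BZ{\mathbb Z}
\def\cS{\mathscr S}
\def\hS{\widehat{\mathscr S}}
\def\cT{\mathcal T}
\def\cC{\mathcal C}
\def\cF{\mathcal F}
\def\cK{\mathcal K}
\def\Prob{\operatorname{Prob}}
\def\ve{\varepsilon}

\begin{document}

\title[Positivity of skein algebras and geodesic lengths]{Positivity of skein algebras and lengths of simple closed geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the functions $e^{-\ell/2}$ on the Teichm\"uller space of a closed surface are dual to the Chebyshev basis of its skein algebra. Positivity of the skein algebra then gives sharp inequalities for hyperbolic surfaces. For example, the sum of $e^{-\ell}$ over all simple closed geodesics is less than $3g-3$, and the sum over any pairwise intersecting family is less than $1$.
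\end{abstract}

\maketitle

\section{Introduction}

\subsection{Positive bases of skein algebras}
Let $\Sigma$ be a closed oriented surface of genus $g\ge 2$, and let $\cS$ be its Kauffman bracket skein algebra over $\BR$ at $q=1$. By a {\em curve} we mean an isotopy class of non-trivial simple closed curves. A {\em lamination} is a finite, possibly empty, sum $\mu=\sum n_ic_i$ of distinct disjoint curves with positive integer weights.

A sequence $(P_n)$ of monic polynomials with $\deg P_n=n$ gives a basis of $\cS$ with elements $P_\mu=\prod P_{n_i}(c_i)$. The sequence is {\em positive} if this basis has non-negative structure constants. The two main examples are the Chebyshev sequences, given by $T_0=S_0=1$ and
$$T_n(x+x^{-1})=x^n+x^{-n},\qquad S_n(x+x^{-1})=x^n+x^{n-2}+\dots+x^{-n}\qquad (n\ge1).$$
The elements $T_\mu$ are called {\em bracelets}, and the $S_\mu$ are called {\em bands}.

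Positivity was conjectured by Fock and Goncharov \cite{FG}, and D.~Thurston \cite{DT} proved it for bracelets at $q=1$. L\^e \cite{Le} showed that $(T_n)$ is a lower bound for all positive sequences, and L\^e, Thurston and Yu \cite{LTY} showed that $(S_n)$ is an upper bound. For generic $q$, bracelets were treated by Frohman and Gelca \cite{FrG} on the torus, by Bousseau \cite{Bo} on two small surfaces, and by Mandel and Qin \cite{MQ} on surfaces with boundary. Queffelec \cite{Q} proved that bands are positive. From this, Arthamonov, Sarafannikov and Solovyev \cite{ASS} recently deduced the quantum positivity of bracelets on closed surfaces.

The conjecture came from Teichm\"uller theory, and with its solution at hand one can ask what it says there. We show that the structure constants of the bracelets give an explicit description of hyperbolic geometry by linear equations. We then show that the positivity of bands imposes sharp inequalities on the lengths of geodesics.

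\subsection{The dual of the bracelets basis}
A point $X$ of the Teichm\"uller space $\cT$ of $\Sigma$ defines an algebra homomorphism $\cS\to\BR$, $a\mapsto a(X)$. It sends a curve $c$ to $2\cosh(\ell_c(X)/2)$, where $\ell_c(X)$ is the length of the geodesic. Put $\ell_\mu=\sum n_i\ell_{c_i}$, and consider the formal series
$$K_X=\sum_\mu e^{-\ell_\mu(X)/2}\,T_\mu ,$$
where $\mu$ runs over all laminations. We multiply a series by an element of $\cS$ term by term, so that a coefficient of the product is an infinite sum of real numbers.

\begin{theorem}\label{r.main1}
(a) For every $X\in\cT$ and $a\in\cS$, the coefficients of $aK_X$ converge absolutely, and
$$a\,K_X=a(X)\,K_X .$$

(b) Conversely, suppose that $K$ is a non-zero series in the bracelets with non-negative coefficients, and that $cK$ is a multiple of $K$ for every curve $c$. Then $K$ is a multiple of $K_X$ for a unique $X\in\cT$.
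\end{theorem}

Thus $\cT$ is the set of Perron--Frobenius eigenrays of the skein algebra, and the geodesic lengths are read off from the entries of the eigenvectors.

Let $t_\gamma(f)$ be the coefficient of $T_\gamma$ in $f$, and let $\tau=t_\emptyset$. Part (a) says that replacing each dual basis vector $t_\gamma$ by the function $e^{-\ell_\gamma/2}$ turns the transpose of multiplication by $a$ into multiplication by the function $a(X)$. In this sense these functions are the basis dual to the bracelets. Applying $\tau$ gives a reproducing formula.

\begin{corollary}\label{r.repro}
For every $a\in\cS$ and $X\in\cT$,
$$a(X)=\sum_\mu \tau(a\,T_\mu)\,e^{-\ell_\mu(X)/2}.$$
\end{corollary}

A closed geodesic, simple or not, defines an element $a\in\cS$ with $a(X)=2\cosh(\ell/2)$, and $a$ is a $\BZ_+$-linear combination of bracelets \cite[Theorem 2]{DT}. Hence the trace of every closed geodesic is a series in the lengths of the simple ones, with non-negative integer coefficients independent of $X$. For a curve $c$ we get
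$$2\sinh(\ell_c/2)=\sum_{i(\mu,c)>0}\tau(c\,T_\mu)\,e^{-\ell_\mu/2}.$$
This may be compared with the identities of McShane \cite{Mc} and Mirzakhani \cite{Mi}, which start from a cusp or a boundary component. The identity of Luo and Tan \cite{LT} holds on closed surfaces, and is a sum of dilogarithms over embedded subsurfaces.

\begin{remark}
The pairing $\tau(ab)$ is the analogue of the trace form on the algebra of theta functions \cite{GHKK,KY}. In that theory the coefficient of a theta function is read off from one monomial, in a chart close to its index \cite{GHKK}. This suggested the role of $e^{-\ell_\gamma/2}$. Our proofs use no cluster coordinates.
\end{remark}

\subsection{Inequalities for simple closed geodesics}
A {\em system} is a set $\sigma$, possibly empty, of pairwise disjoint curves. We regard it as a lamination with weights $1$, so that $\ell_\sigma$ is its total length.

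\begin{theorem}\label{r.main2}
Let $X\in\cT$. For every system $\sigma$,
\begin{equation}\label{eq.p}
p(\sigma):=\sum_{\rho\supset\sigma}(-1)^{|\rho\setminus\sigma|}\,e^{-\ell_\rho(X)}\ \ge\ 0,
\end{equation}
where $\rho$ runs over systems. Consequently there is a random system $\Gamma$, unique in law, such that
$$\Prob(\sigma\subset\Gamma)=e^{-\ell_\sigma(X)}\quad\text{for every system }\sigma .$$
Moreover, $\Prob(\Gamma=\emptyset)\ge\prod_{c\in P}e^{-\ell_c(X)}\tanh(\ell_c(X)/2)$ for every pants decomposition $P$.
\end{theorem}

So every closed hyperbolic surface carries a canonical random multicurve, in which a geodesic of length $\ell$ occurs with probability $e^{-\ell}$. Disjoint geodesics occur independently, and intersecting ones never occur together. In combinatorial terms, the weights $e^{-\ell}$ on the intersection graph of curves satisfy Shearer's condition for the Lov\'asz local lemma \cite{Sh,SS}.

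\begin{corollary}\label{r.kraft}
Let $\cF$ be a set of simple closed geodesics on $X$ containing no $k+1$ pairwise disjoint members, where $k\ge1$. Then $\sum_{c\in\cF}e^{-\ell_c(X)}<k$. In particular,
$$\sum_{\text{all simple }c}e^{-\ell_c(X)}<3g-3,\qquad\text{and}\qquad \sum_{c\in\cF}e^{-\ell_c(X)}<1\ \text{ if the members of $\cF$ pairwise intersect.}$$
\end{corollary}

Both constants are sharp, and the second inequality fails if $e^{-\ell}$ is replaced by $e^{-s\ell}$ with $s<1$; see Remark \ref{rem.sharp}. The second inequality is a collar lemma for arbitrarily many geodesics at once, and it does not involve the genus.

\begin{remark}
On a once-punctured torus any two simple closed geodesics intersect, and McShane's identity states that $\sum 2/(1+e^{\ell_c})=1$. We do not know whether the weight $e^{-\ell}$ in Corollary \ref{r.kraft} can always be raised to $2/(1+e^\ell)$.
\end{remark}

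\subsection{Plan of the paper}
Section \ref{sec:prelim} collects the known results that we use. In Section \ref{sec:unique} we show that a limit of positive elements which behaves like an eigenvector must be some $K_X$. In Section \ref{sec:exist} we construct such a limit for each $X$ from products of curves. Theorem \ref{r.main2} is deduced in Section \ref{sec:random}, and Theorem \ref{r.main1} in Section \ref{sec:eigen}. Queffelec's theorem is used only in Section \ref{sec:random}.

\section{Skein algebras and hyperbolic structures}\label{sec:prelim}

\subsection{The skein algebra at $q=1$}
The algebra $\cS$ is spanned by link diagrams on $\Sigma$, subject to two relations: a crossing equals the sum of its two smoothings, and a trivial loop equals $-2$. The product is the union of diagrams, and it is commutative. The multicurves $b_\mu=\prod c_i^{n_i}$ form a basis \cite{PS}. Since $\cS$ is finitely generated \cite{Bu2}, it is generated by finitely many curves.

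\subsection{Bases}
We use the following two positivity results.

\begin{theorem}\label{r.pos}
(a) {\rm(\cite[Theorem 1]{DT})} A product of bracelets is a $\BZ_+$-linear combination of bracelets.

(b) {\rm(\cite[Theorem 4.7]{Q})} A product of bands is a $\BZ_+$-linear combination of bands.
\end{theorem}

Part (b) is the case $q=1$ of Queffelec's theorem. For the passage from his conventions to the Kauffman bracket, see the proof of \cite[Corollary B]{ASS}.

Let $\hS$ be the space of all formal series $\sum k_\mu T_\mu$, with coefficientwise convergence. We write $f\le f'$ if $t_\gamma(f)\le t_\gamma(f')$ for all $\gamma$. Let $\cS_+$ and $\hS_+$ be the cones of elements $\ge0$. By Theorem \ref{r.pos}(a), $\cS_+$ is closed under multiplication. Expanding $(x+x^{-1})^n$ shows that $T_\mu\le b_\mu$. Since $\tau(T_\gamma^2)\ge1$, we also have
\begin{equation}\label{eq.tau}
t_\gamma(f)\le\tau(T_\gamma f)\qquad\text{for } f\in\cS_+ .
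\end{equation}

For $a\in\cS_+$ and $K\in\hS_+$, the product $aK=\sum_\mu t_\mu(K)\,aT_\mu$ has coefficients in $[0,\infty]$. All terms being non-negative, $a(bK)=(ab)K$ for $a,b\in\cS_+$, and \eqref{eq.tau} extends to $\hS_+$. If $T_\alpha K$ has finite coefficients for every $\alpha$, then $aK$ is defined for all $a\in\cS$ by linearity.

\subsection{Teichm\"uller space}
For the homomorphism $a\mapsto a(X)$ see \cite[Section 1]{DT}. A lamination has at most $3g-3$ components, so with $D=2^{3g-3}$ we have
\begin{equation}\label{eq.size}
1\le e^{\ell_\mu(X)/2}\le T_\mu(X)\le D\,e^{\ell_\mu(X)/2}.
\end{equation}
In particular $t_\gamma(f)\le f(X)$ for $f\in\cS_+$. The number of laminations of length at most $L$ grows polynomially in $L$ \cite{BS}. Hence $\sum_\mu e^{-\ve\ell_\mu(X)}<\infty$ for every $\ve>0$.

We need four further facts.

\begin{itemize}
\item[(H1)] {\em If $\chi:\cS\to\BR$ is an algebra homomorphism with $\chi(c)>2$ for all curves $c$, then $\chi$ is evaluation at a point of $\cT$.}

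Luo \cite[Theorems 1 and 2]{Luo} proved that a function on curves with values greater than $2$ is of the form $2\cosh(\ell_c(X)/2)$ if and only if it satisfies the Fricke relations on all incompressible one-holed tori and four-holed spheres. These relations hold in $\cS$ by \cite{BP}.

\item[(H2)] {\em If $\ell_c(X')\le\ell_c(X)$ for all curves $c$, then $X'=X$.}

This is due to W.~Thurston \cite[Section 3]{WT}.

\item[(H3)] {\em Let $v:\cS\to\BR$ be linear, with $v(ab)=a(X)v(b)+b(X)v(a)$ for all $a,b$. If $v(c)\ge0$ for all curves $c$, then $v=0$.}

After a choice of spin structure, $\cS$ is the real coordinate ring of the $SL_2$-character variety \cite{Ba,Bu1,PS,CM}. This variety is smooth at Fuchsian characters, and $\cT$ is open in its real locus \cite{Go}. So $v$ is the derivative along a tangent vector to $\cT$ at $X$. Along every non-zero tangent vector, the length of some curve has negative derivative \cite[Theorem 5.1]{WT}.

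\item[(H4)] {\em Let $X\in\cT$. The set of $X'\in\cT$ with $\ell_c(X')\ge\frac12\ell_c(X)$ for all curves $c$ is compact. For each lamination $\mu$ it contains a point with $\ell_\mu(X')=\frac12\ell_\mu(X)$.}

The set is a closed ball of W.~Thurston's asymmetric metric, and such balls are compact \cite{PT}. To find $X'$, go backwards from $X$ along the stretch line directed by a maximal geodesic lamination containing $\mu$; see \cite[Section 4]{WT} and \cite{Th}.
\end{itemize}

\section{Limits of positive elements}\label{sec:unique}

\subsection{Multiplication by a curve}
The first lemma is the point where the Chebyshev polynomials $T_n$ are singled out.

\begin{lemma}\label{r.rec}
If a curve $c$ is a component of a lamination $\gamma$, then for all $f\in\cS$,
$$t_\gamma(cf)=t_{\gamma+c}(f)+t_{\gamma-c}(f).$$
\end{lemma}

\begin{proof}
We may assume $f=T_\mu$. If $i(c,\mu)=0$, the formula follows from $T_1T_0=T_1$, $T_1T_1=T_2+2$, and $T_1T_n=T_{n+1}+T_{n-1}$ for $n\ge2$.

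Suppose $i(c,\mu)>0$. Then the right side is $0$. Let $\pi:\cS\to\cS$ be the linear map which fixes the multicurves having $c$ as a component and kills all other multicurves. Since $t_\gamma=t_\gamma\circ\pi$, it is enough to show that $\pi(cT_\mu)=0$.

Let $y_1,\dots,y_r$ be the components of $\mu$ that meet $c$. Let $\beta$ be any multicurve made of copies of the other components of $\mu$. Denote the constant term of $(x+x^{-1})^n$ by $\kappa(n)$.

\smallskip\noindent
{\bf Claim.} For all $n_1,\dots,n_r\ge0$ one has $\pi(c\,y_1^{n_1}\cdots y_r^{n_r}\beta)=\kappa(n_1)\cdots\kappa(n_r)\,c\beta$.

\smallskip
The claim gives $\pi(cT_\mu)=0$ by linearity, because $r\ge1$ and $T_n(x+x^{-1})$ has no constant term for $n\ge1$.

\smallskip\noindent
{\em Proof of Claim.} We may assume that some $n_j>0$. Let $\nu$ be the multicurve $y_1^{n_1}\cdots y_r^{n_r}$. Draw $c$, $\nu$ and $\beta$ in minimal position. Then $\beta$ misses $c\cup\nu$, and the $N=i(c,\nu)$ crossings cut $\nu$ into $N$ arcs.

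Consider a complete smoothing of $c\cup\nu$. Each end of an arc of $\nu$ is joined to an arc of $c$, which lies on one of the two sides of $\nu$. Call the arc of $\nu$ {\em traversed} if the sides at its two ends are different. A component $L$ of the smoothing can be perturbed so that it meets $\nu$ once for each traversed arc that it contains, and nowhere else.

Suppose $L$ is isotopic to $c$. Then $i(L,\nu)=N$, so all $N$ arcs are traversed and lie in $L$. Every component of the smoothing contains an arc of $\nu$, so $L$ is the whole smoothing.

An arc is traversed exactly when the crossings at its ends are smoothed with the same handedness. So the smoothings with all arcs traversed correspond to choices of a sign $\epsilon_s=\pm1$ for each circle $s$ of $\nu$. Such a smoothing is obtained by cutting $c$ along each $s$ and regluing the strands with a cyclic shift by $\epsilon_s$. Complete $y_1,\dots,y_r$ to a pants decomposition. The smoothing then has the Dehn--Thurston coordinates \cite{PH} of $c$, except that the twist at $y_j$ is changed by the sum of the $\epsilon_s$ over the $n_j$ copies of $y_j$. It is therefore isotopic to $c$ if and only if these $r$ sums vanish. There are $\kappa(n_1)\cdots\kappa(n_r)$ such choices, and each contributes $c\beta$.
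\end{proof}

A similar count of arcs that turn back appears in \cite[Lemma 4.11]{Mu} and \cite[Proposition 3.1]{ASS}.

\begin{lemma}\label{r.return}
For every curve $c$ there are a curve $y$ and a non-zero $R\in\cS_+$ such that $y\,T_n(c)\ge R$ for all odd $n\ge 1$.
\end{lemma}

\begin{proof}
Since $g\ge2$, the curve $c$ is a non-peripheral curve of a four-holed sphere whose boundary curves are non-trivial in $\Sigma$. Let $y_k$, $k\in\BZ$, be the curves of this subsurface that meet $c$ twice, where $y_{k+1}$ is the half twist of $y_k$ along $c$. Smoothing the two crossings gives
$$c\,y_k=y_{k+1}+y_{k-1}+R_k .$$
Here $R_k$ is a sum of two products of boundary curves, and it depends only on the parity of $k$. By induction on $n\ge1$, the Chebyshev recursion gives
$$T_n(c)\,y_0=y_n+y_{-n}+\sum_{|k|<n}R_k\,S_{n-1-|k|}(c),$$
which is a special case of \cite[Proposition 3.2]{ASS}. All terms lie in $\cS_+$. For odd $n$ the term with $k=n-1$ equals $R_0$. Take $y=y_0$ and $R=R_0$.
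\end{proof}

\subsection{Limit pairs}

\begin{definition}
A {\em limit pair} consists of an algebra homomorphism $\chi:\cS\to\BR$ and a series $K\in\hS$ with $\tau(K)=1$, such that for some sequence $F_j\in\cS_+$ one has
$$aF_j\to\chi(a)K\qquad\text{for every } a\in\cS .$$
\end{definition}

\begin{proposition}\label{r.pair}
If $(\chi,K)$ is a limit pair, then $\chi$ is evaluation at some $X\in\cT$, and $K=K_X$.
\end{proposition}

\begin{proof}
Taking $a=1$ shows that $F_j\to K$, so $K\in\hS_+$. Also $\chi(a)=\lim\tau(aF_j)\ge0$ for $a\in\cS_+$.

Fix a curve $c$, and a lamination $\gamma$ which is disjoint from $c$ and does not contain it. Put $x_n=t_{\gamma+nc}(K)\ge0$ for $n\ge0$. Applying Lemma \ref{r.rec} to $F_j$ and passing to the limit, we get
\begin{equation}\label{eq.rec}
x_{n+1}+x_{n-1}=\chi(c)\,x_n\qquad(n\ge1).
\end{equation}

Take $y$ and $R$ as in Lemma \ref{r.return}. For every $N$,
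$$yF_j\ \ge\sum_{n\le N\text{ odd}}t_{\gamma+nc}(F_j)\,y\,T_n(c)\,T_\gamma\ \ge\ \Big(\sum_{n\le N\text{ odd}}t_{\gamma+nc}(F_j)\Big)RT_\gamma .$$
The element $RT_\gamma\in\cS_+$ is non-zero, since it is positive on $\cT$. Choose $\delta$ with $t_\delta(RT_\gamma)>0$. Apply $t_\delta$, and let first $j$ and then $N$ tend to infinity. This gives
\begin{equation}\label{eq.sum}
\sum_{n\text{ odd}}x_n\ \le\ \frac{\chi(y)\,t_\delta(K)}{t_\delta(RT_\gamma)}\ <\ \infty .
\end{equation}

We have $T_n(\chi(c))\ge0$ for all $n\ge1$, which forces $\chi(c)\ge2$. Suppose $\chi(c)=2$, and take $\gamma=\emptyset$. By \eqref{eq.rec}, $x_n=1+Bn$ for some $B$, and $B\ge0$ because $x_n\ge0$. This contradicts \eqref{eq.sum}. Hence $\chi(c)>2$ for all curves, and by (H1) $\chi$ is evaluation at some $X\in\cT$.

Now \eqref{eq.rec} gives $x_n=Ae^{-n\ell_c(X)/2}+Be^{n\ell_c(X)/2}$, and \eqref{eq.sum} gives $B=0$. Thus
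$$t_{\gamma+nc}(K)=e^{-n\ell_c(X)/2}\,t_\gamma(K).$$
Induction on the number of components, starting from $\tau(K)=1$, shows that $K=K_X$.
\end{proof}

\section{Approximation by products of curves}\label{sec:exist}

Let $\cC\subset\cS_+$ be the cone of non-negative linear combinations of products of curves, the empty product included. The following result is the source of both main theorems. Its proof is a Krein--Rutman argument, of the kind used to construct harmonic functions of random walks.

\begin{theorem}\label{r.approx}
For every $X\in\cT$ there is a sequence $F_j\in\cC$ such that $aF_j\to a(X)K_X$ for every $a\in\cS$.
\end{theorem}

\begin{proof}
Consider the space of linear maps $\Theta:\cS\to\hS$, with the topology of convergence of each coordinate $t_\gamma(\Theta(T_\mu))$. It is a countable product of lines, hence locally convex and metrizable. Let $\cK$ be the closure of the set of maps $a\mapsto aF$ with $F\in\cC$. It is a closed convex cone, and its elements send $\cS_+$ into $\hS_+$. By \eqref{eq.tau} and $T_\mu\le b_\mu$, every $\Theta\in\cK$ satisfies
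\begin{equation}\label{eq.bound}
0\le t_\gamma(\Theta(T_\mu))\le\tau(\Theta(b_\gamma b_\mu)).
\end{equation}

Let $B$ be the set of $\Theta\in\cK$ such that $\tau(\Theta(1))=1$ and
\begin{equation}\label{eq.sub}
\Theta(ca)\le c(X)\,\Theta(a)\qquad\text{for all curves $c$ and all } a\in\cS_+ .
\end{equation}
The set $B$ is closed and convex. By repeated use of \eqref{eq.sub}, the right side of \eqref{eq.bound} is at most $b_\gamma(X)b_\mu(X)$ on $B$. Hence $B$ is compact.

\smallskip\noindent
{\em Step 1: $B$ is not empty.} List all curves as $c_1,c_2,\dots$. Fix $k\ge1$, and put $r_i=c_i(X)+1/k$ for $i\le k$. Define
$$\Theta_k(a)=\sum_{n_1,\dots,n_k\ge0}a\prod_{i=1}^k(c_i/r_i)^{n_i}.$$
The sum converges in $\hS$, because $t_\gamma(f)\le f(X)$ for $f\in\cS_+$ and $c_i(X)<r_i$. Thus $\Theta_k\in\cK$ and $\tau(\Theta_k(1))\ge1$. Shifting the index $n_i$ shows that $\Theta_k(c_ia)\le r_i\Theta_k(a)$ for $i\le k$ and $a\in\cS_+$.

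Divide $\Theta_k$ by $\tau(\Theta_k(1))$. By \eqref{eq.bound}, each coordinate of the resulting maps stays bounded as $k\to\infty$. So a subsequence converges, and its limit lies in $B$.

\smallskip\noindent
{\em Step 2: $B$ contains a common eigenvector.} For a curve $c$ define $c\Theta$ by $(c\Theta)(a)=\Theta(ca)$. These operators are continuous and commute with each other. They preserve $\cK$ and condition \eqref{eq.sub}. Hence
$$\Phi_c(\Theta)=\frac{\Theta+c\Theta}{1+\tau(\Theta(c))}$$
is a continuous map $B\to B$. By the Schauder--Tychonoff theorem, $\Phi_{c_1}$ has a fixed point. So for some $\lambda_1\in\BR$ the set
$$B_1=\{\Theta\in B\mid c_1\Theta=\lambda_1\Theta\}$$
is non-empty. It is compact and convex, and $\Phi_{c_2}$ preserves it. Repeating the argument, we get non-empty compact sets $B_1\supset B_2\supset\cdots$ with $c_i\Theta=\lambda_i\Theta$ on $B_i$. Choose $\Theta$ in their intersection.

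\smallskip\noindent
{\em Step 3: conclusion.} Put $K=\Theta(1)$ and $\chi(a)=\tau(\Theta(a))$. Products of curves span $\cS$, so $\Theta(a)=\chi(a)K$ for all $a$, and $\chi$ is an algebra homomorphism. Since $\Theta\in\cK$, there are $F_j\in\cC$ with $aF_j\to\chi(a)K$ for all $a$. Thus $(\chi,K)$ is a limit pair.

By Proposition \ref{r.pair}, $\chi$ is evaluation at some $X'\in\cT$, and $K=K_{X'}$. By \eqref{eq.sub}, $c(X')\le c(X)$ for every curve $c$. Hence $X'=X$ by (H2).
\end{proof}

\begin{remark}
By L\^e's theorem \cite{Le}, a positive sequence $(P_n)$ over $\BZ$ has $P_1=T_1$. So every element of $\cC$ has non-negative coordinates in the basis $(P_\mu)$, and each positive sequence yields inequalities for the coefficients of $K_X$. By the upper bound of \cite{LTY}, the strongest of them come from the bands.
\end{remark}

\section{Proof of Theorem \ref{r.main2}}\label{sec:random}

Fix $X\in\cT$, and take $F_j\in\cC$ as in Theorem \ref{r.approx}. Every curve is a band. By Theorem \ref{r.pos}(b), each $F_j$ is therefore a non-negative combination of bands.

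\subsection{The inequalities}
Let $\cF$ be a finite set of curves and $\sigma\subset\cF$ a system. Define a linear functional on $\hS$ by
$$\psi_{\sigma,\cF}=\sum_{\sigma\subset\rho\subset\cF}(-1)^{|\rho\setminus\sigma|}\,t_{2\rho},$$
where $\rho$ runs over systems.

\begin{lemma}\label{r.psi}
One has $\psi_{\sigma,\cF}(S_\gamma)=1$ if all weights of $\gamma$ are even and the set of components of $\gamma$ lying in $\cF$ is $\sigma$. Otherwise $\psi_{\sigma,\cF}(S_\gamma)=0$.
\end{lemma}

\begin{proof}
We have $S_n=T_n+T_{n-2}+\cdots$, ending with $T_1$ or $T_0=1$. Hence $t_{2\rho}(S_\gamma)=1$ if all weights of $\gamma$ are even and every curve of $\rho$ is a component of $\gamma$. In all other cases $t_{2\rho}(S_\gamma)=0$. The lemma follows by inclusion-exclusion.
\end{proof}

The lemma shows that $\psi_{\sigma,\cF}(F_j)\ge0$. The functional involves only finitely many coefficients, so we may let $j\to\infty$:
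$$\sum_{\sigma\subset\rho\subset\cF}(-1)^{|\rho\setminus\sigma|}e^{-\ell_\rho(X)}=\psi_{\sigma,\cF}(K_X)\ge0 .$$
The series \eqref{eq.p} converges absolutely. Letting $\cF$ increase to the set of all curves, we obtain $p(\sigma)\ge0$.

A system has at most $2^{3g-3}$ subsets, so the double sum in M\"obius inversion converges absolutely. It gives
$$\sum_{\sigma\supset\rho}p(\sigma)=e^{-\ell_\rho(X)}\qquad\text{for every system }\rho .$$
The case $\rho=\emptyset$ shows that $p$ is a probability distribution. A random system $\Gamma$ with this law has the required property. Conversely, inclusion-exclusion shows that the property determines the law.

\subsection{The probability of the empty system}
Let $P$ be a pants decomposition, and let $s_\gamma(f)$ be the coefficient of $S_\gamma$ in the band expansion of $f$. If $P+2\rho$ occurs in the bracelet expansion of a band, then that band is supported on $P$ and has odd weights. As in Lemma \ref{r.psi}, it follows that
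$$s_P=\sum_{\rho\subset P}(-1)^{|\rho|}\,t_{P+2\rho}\qquad\text{on }\cS .$$
Since $c^2=S_2(c)+1$, we have $s_\emptyset(S_P^2)=1$. By Lemma \ref{r.psi} and Theorem \ref{r.pos}(b),
$$\psi_{\emptyset,\cF}(S_PF_j)\ \ge\ s_\emptyset(S_PF_j)\ \ge\ s_P(F_j).$$
Let $j\to\infty$, and then let $\cF$ increase to the set of all curves. We get
$$p(\emptyset)\prod_{c\in P}2\cosh(\ell_c/2)\ \ge\ \prod_{c\in P}e^{-\ell_c/2}(1-e^{-\ell_c}),$$
which is the stated bound. This completes the proof of Theorem \ref{r.main2}. \qed

\begin{proof}[Proof of Corollary \ref{r.kraft}]
The sum $\sum_{c\in\cF}e^{-\ell_c}$ is the expectation of $|\Gamma\cap\cF|$. This random variable is at most $k$, and it vanishes with probability at least $p(\emptyset)>0$.
\end{proof}

\begin{remark}\label{rem.sharp}
Pinching $k$ disjoint curves shows that the constant $k$ is sharp for $1\le k\le3g-3$.

For the exponent, fix $0<s<1$ and a curve $c$ in a one-holed torus with fixed boundary length. Let $\ell_c=\ve\to0$. The torus contains at least $1/\ve$ curves which meet $c$ once and have length at most $2\log(1/\ve)+C$, where $C$ does not depend on $\ve$. Together with $c$ they form a pairwise intersecting family. The sum of $e^{-s\ell}$ over this family is at least $e^{-s\ve}+e^{-sC}\ve^{2s-1}$, which exceeds $1$ for small $\ve$.
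\end{remark}

\begin{remark}
By doubling, Corollary \ref{r.kraft} also holds on compact oriented hyperbolic surfaces with geodesic boundary. Letting boundary lengths tend to $0$ gives the non-strict inequality on surfaces with cusps.
\end{remark}

\section{Proof of Theorem \ref{r.main1}}\label{sec:eigen}

Infinitely many bracelets contribute to each coefficient of $aK_X$. So Theorem \ref{r.approx} gives at first only an inequality between $aK_X$ and $a(X)K_X$. We will show that a non-zero difference would produce a tangent vector to $\cT$ along which no curve gets shorter.

\subsection{The defect}
Fix $X\in\cT$ and write $K=K_X$. Let $a\in\cS_+$, and let $M$ be a finite set of laminations. With $F_j$ as in Theorem \ref{r.approx}, we have
$$aF_j\ge\sum_{\mu\in M}t_\mu(F_j)\,aT_\mu .$$
Letting $j\to\infty$ and then enlarging $M$ gives $aK\le a(X)K$. Hence the coefficients of $aK$ converge absolutely for every $a\in\cS$. Define
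$$\delta_a=a(X)K-aK .$$
This is linear in $a$. For $a,b\in\cS_+$ we have
\begin{equation}\label{eq.delta}
0\le\delta_a\le a(X)K,\qquad \delta_{ab}=b(X)\,\delta_a+a\,\delta_b .
\end{equation}

\subsection{Damped evaluation}
For $0<\ve\le\frac12$ and a series $H$, put
$$\langle H\rangle_\ve=\sum_\gamma t_\gamma(H)\,T_\gamma(X)^{1-\ve}.$$
By \eqref{eq.size}, $\langle K\rangle_\ve\le D\sum_\gamma e^{-\ve\ell_\gamma(X)/2}<\infty$. The next lemma says that this functional is nearly multiplicative, uniformly in $H$.

\begin{lemma}\label{r.damp}
For every $a\in\cS_+$ there is a constant $C_a$ such that
$$\big|\langle aH\rangle_\ve-a(X)\langle H\rangle_\ve\big|\le C_a\,\ve\,\langle H\rangle_\ve$$
for all $0<\ve\le\frac12$ and all $H\in\hS_+$ with $\langle H\rangle_\ve<\infty$.
\end{lemma}

\begin{proof}
It is enough to treat $a=T_\alpha$ and $H=T_\mu$, with a constant independent of $\mu$. Put
$$p_\gamma=\frac{t_\gamma(T_\alpha T_\mu)\,T_\gamma(X)}{T_\alpha(X)\,T_\mu(X)},\qquad Q_\gamma=\frac{T_\mu(X)}{T_\gamma(X)} .$$
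Then $p_\gamma\ge0$ and $\sum p_\gamma=1$. Moreover
$$\frac{\langle T_\alpha T_\mu\rangle_\ve}{T_\alpha(X)\langle T_\mu\rangle_\ve}=\sum_\gamma p_\gamma Q_\gamma^{\ve}.$$

If $p_\gamma>0$, then $t_\gamma(T_\alpha T_\mu)\ge1$, and so $Q_\gamma\ge T_\alpha(X)^{-1}$. Thus the sum is at least $T_\alpha(X)^{-\ve}$.

For an upper bound, take $X'$ as in (H4) for the lamination $\mu$. By \eqref{eq.size},
$$T_\gamma(X)^{1/2}\le D^{1/2}\,T_\gamma(X')\quad\text{for all }\gamma,\qquad T_\mu(X')\le D\,T_\mu(X)^{1/2}.$$
Therefore
$$\sum_\gamma p_\gamma Q_\gamma^{1/2}
=\frac{\sum_\gamma t_\gamma(T_\alpha T_\mu)\,T_\gamma(X)^{1/2}}{T_\alpha(X)\,T_\mu(X)^{1/2}}
\le\frac{D^{1/2}\,T_\alpha(X')\,T_\mu(X')}{T_\alpha(X)\,T_\mu(X)^{1/2}}
\le D^{3/2}\,\frac{T_\alpha(X')}{T_\alpha(X)} .$$
The point $X'$ lies in a compact set independent of $\mu$. So the right side is at most a constant $M_\alpha$. By Jensen's inequality, $\sum p_\gamma Q_\gamma^\ve\le M_\alpha^{2\ve}$. Both bounds are $1+O(\ve)$, uniformly in $\mu$.
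\end{proof}

\subsection{Proof of part (a)}
Put $m_\ve(a)=\langle\delta_a\rangle_\ve$. By \eqref{eq.delta}, this is a finite linear functional on $\cS$, non-negative on $\cS_+$, with $m_\ve(1)=0$. For fixed $a,b\in\cS_+$, Equation \eqref{eq.delta} and Lemma \ref{r.damp} give
\begin{equation}\label{eq.leib}
m_\ve(ab)=b(X)\,m_\ve(a)+\big(a(X)+O(\ve)\big)\,m_\ve(b).
\end{equation}

Choose curves $e_1,\dots,e_k$ that generate $\cS$. If every $\delta_{e_i}$ is $0$, then \eqref{eq.delta} shows that $\delta_a=0$ for all monomials $a$ in the $e_i$. Then $\delta_a=0$ for all $a\in\cS$, which is the assertion.

Suppose instead that some $\delta_{e_i}\neq0$. Then $N_\ve=\sum_i m_\ve(e_i)$ is positive for all $\ve$. By \eqref{eq.leib} and induction on the degree of a monomial, $m_\ve(a)/N_\ve$ is bounded in $\ve$ for each $a\in\cS$. Since $\cS$ has countable dimension, there is a sequence $\ve\to0$ along which
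$$v(a)=\lim m_\ve(a)/N_\ve$$
exists for all $a$. By \eqref{eq.leib}, $v(ab)=a(X)v(b)+b(X)v(a)$ for $a,b\in\cS_+$, and hence for all $a,b\in\cS$. Also $v(c)\ge0$ for every curve $c$, while $\sum_i v(e_i)=1$. This contradicts (H3). \qed

\subsection{Proof of part (b)}
Let $K$ be as in the statement. For every product $a$ of curves, $aK$ is a multiple of $K$. Since $T_\alpha\le b_\alpha$, the series $T_\alpha K$ has finite coefficients for all $\alpha$. So $aK$ is defined for all $a\in\cS$, and $aK=\chi(a)K$ for an algebra homomorphism $\chi$.

By \eqref{eq.tau}, $t_\gamma(K)\le\chi(T_\gamma)\,\tau(K)$ for all $\gamma$. As $K\ne0$, we get $\tau(K)>0$, and we may assume $\tau(K)=1$.

Let $F_j\in\cS_+$ be the partial sums of $K$ over an increasing sequence of finite sets exhausting all laminations. By monotone convergence and linearity, $aF_j\to aK=\chi(a)K$ for all $a$. Thus $(\chi,K)$ is a limit pair, and $K=K_X$ for some $X$ by Proposition \ref{r.pair}. The point $X$ is unique by (H2). This completes the proof of Theorem \ref{r.main1}. \qed

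\end{document}
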